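\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hm}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\Er}{E^{\rm reg}}
\newcommand{\En}{E^{\rm near}}
\newcommand{\Ef}{E^{\rm far}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Size}{Size}
\DeclareMathOperator{\lev}{lev}

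\begin{document}
\title[Nonexistence of size minimizers]{Nonexistence of Size Minimizers for an elliptic Plateau problem with smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a real analytic simple closed curve $\Gamma\subset\R^n$ and a real analytic, translation invariant, elliptic integrand $F$ such that no integral current with boundary $\Gamma$ minimizes the $F$-size, i.e.\ the integral of $F$ counted without multiplicity. The same is true for an open set of curves and integrands, and the mass of every minimizing sequence tends to infinity. Thus the existence theorem for the Reifenberg Plateau problem with elliptic integrands has no counterpart for integral currents. The dimension $n$ is large, and $F$ is not the area.
\end{abstract}
\maketitle

\section{Introduction}

A surface bounded by a curve can be understood as a compact set in which the curve is homologous to zero, or as an integral current whose boundary is the curve. When the area is counted without multiplicity, as it should be for soap films, the two Plateau problems look almost the same. The first one has a solution for every elliptic integrand. We shall prove that the second one may have none, even when all the data are real analytic.

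The problem for sets goes back to Reifenberg \cite{Rei}, who solved it in \v{C}ech homology with compact coefficient groups. Almgren \cite{Alm} introduced elliptic integrands and general groups. Fang \cite{Fang} proved existence for any compact boundary, any commutative group, and a class of integrands that contains the elliptic ones; see also \cite{FK,HP,DDG}. In particular one may take integer coefficients. It is then natural to try to put multiplicities on the minimizing set and get a size minimizing current; this missing step is pointed out in \cite{Fang}.

We need a few definitions. Currents will have compact support, and we refer to \cite{Fed} for their basic properties. If $T$ is an integral $k$-current, we denote by $\M(T)$ its mass, by $E_T$ the rectifiable set where its density is positive, and we set $\Size(T)=\Hm^k(E_T)$. An \emph{integrand} is a continuous function $F:\R^n\times G(n,2)\to(0,+\infty)$, where $G(n,2)$ is the Grassmann manifold of unoriented $2$-planes. For a $2$-rectifiable set $E$ and an integral $2$-current $T$ we put
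\[
\F(E)=\int_E F(x,T_xE)\,d\Hm^2(x),\qquad \F(T)=\F(E_T).
\]
For an oriented closed curve $\Gamma$ we put
\[
m(\Gamma,F)=\inf\{\F(T)\;;\;T\text{ is an integral current and }\partial T=\Gamma\}.
\]

\begin{definition}\label{def:ell}
An integrand $F$ that does not depend on the point is \emph{elliptic} if there is $c>0$ such that
\[
\F(S)-\F(D)\geq c\,\big(\Hm^2(S)-\Hm^2(D)\big)
\]
whenever $D$ is a flat disk and $S$ is a compact $2$-rectifiable set such that no Lipschitz map of $\R^n$ that fixes $\partial D$ pointwise sends $S$ into $\partial D$.
\end{definition}

This is Almgren's notion \cite{Alm}. Here is our result.

\begin{theorem}\label{thm:main}
There exist an integer $n$, a real analytic elliptic integrand $F^*:G(n,2)\to(0,+\infty)$, a number $c_*>0$, and a nonempty $C^1$-open set $\mathcal B$ of smooth oriented simple closed curves in $\R^n$, with the following property. If $\Gamma\in\mathcal B$ and $F$ is an integrand with $\sup|F-F^*|<c_*$, then there is $c>0$ such that
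\begin{equation}\label{eq:main}
\F(T)\geq m(\Gamma,F)+c\,\big(1+\M(T)\big)^{-8}
\end{equation}
for every integral current $T$ with $\partial T=\Gamma$. In particular, the infimum $m(\Gamma,F)$ is not attained.
\end{theorem}

Notice that $\mathcal B$ contains real analytic curves. Also, $F^*$ is the restriction of a norm on $\Lambda_2\R^n$. So for $F^*$ and $\Gamma\in\mathcal B$ there is a mass minimizing current, by \cite{FF} and \cite[5.1]{Fed}, and a minimizing set in \v{C}ech homology over $\Z$, by \cite{Fang}, but there is no size minimizing current.

The existence of size minimizers has mostly been discussed for the area, $F\equiv1$. Morgan \cite{Mor} obtained it for smooth boundaries lying on the boundary of a convex body. De Pauw and Hardt \cite{DH} minimized energies between mass and size. De Pauw \cite{DP} and Fang, Feuvrier and Liu \cite{FFL} compared the infimum with that of the Reifenberg problem; the existence question is recorded as open in \cite{FFL}, and is discussed in \cite{Dav}. For the related sliding problem, David and Labourie \cite{DL} proved existence under a geometric condition on the curve. To our knowledge, Theorem~\ref{thm:main} is the first example of nonexistence of size minimizers with a smooth boundary and a smooth elliptic integrand.

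We should say what the theorem does not do. Our integrand is far from the area, and we prove nothing about $F\equiv1$, except that an existence proof in all codimensions must use more than ellipticity. We have not tried to make $n$ small, and we do not treat singular homology.

\medskip
The proof has three ingredients. The first one is a mapping telescope $Y$: an infinite chain of cylinders shrinking to a point, each attached to the next one by a map of degree $1024$. From one cylinder to the next, the area is divided by $64$ and the multiplicity is multiplied by $1024$. A minimizer would normally cut $Y$ off with a small disk. To prevent this, we attach another sheet to $Y$ along a tight helix. The multiplicity jumps at each turn of the helix, so any cheap competitor must pay for nearly all of $Y$, and the disk becomes a pure loss.

The second ingredient keeps this other sheet in place. The sheet is a graph over the plane, and its tangent plane determines the position of the point up to a power of the scaling. This lets a translation invariant integrand imitate one that depends on the position. The underlying map is a singular minimizer of a polyconvex integral in the plane. The first such minimizer for a smooth strongly polyconvex integral is due to Guerra and Tione \cite{GT}. We need to prescribe some components and to have stability, so we give a separate construction. It uses the relations between minors, as in \cite{Ball}, and a rigidity estimate in the spirit of \cite{FJM}.

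The third ingredient is stability. The integrand that we first construct is only Lipschitz, and we must smooth it without losing the small scales. We make it stiff on one ring and soft on the next, so that perturbations decay faster than the scale. An almost minimizing current which is close to the model at one scale is then close to it at the next scale (Proposition~\ref{prop:step}).

\section{Nonexistence of size minimizers under a smooth boundary condition}

In this section we construct the integrand and the curves, and prove Theorem~\ref{thm:main}.

Up to null sets, $E_{T+T'}\subset E_T\cup E_{T'}$ and $E_{\varphi_\#T}\subset\varphi(E_T)$, and almost every slice of $T$ is carried by the corresponding slice of $E_T$. So the sizes of images, slices and homotopies can be estimated by the area and coarea formulas, whatever the multiplicities are. We shall do this without further comment.

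We view functions on $G(n,2)$ as even, $1$-homogeneous functions of simple $2$-vectors $\xi$. For a linear map $\pi$ we set $J_\pi(\xi)=|\Lambda_2\pi(\xi)|$. For linear maps $a,b$, we denote by $|da\wedge db|$ the Euclidean norm of the matrix $\big((da_i\wedge db_k)(\xi)\big)$.

\begin{definition}
A \emph{projection integrand} is the supremum of a uniformly bounded family of finite sums $\sum_b t_bJ_{\pi_b}$, where $t_b\geq0$ and the $\pi_b:\R^n\to\R^2$ are linear. It may vanish on some planes.
\end{definition}

This class is stable under sums, maxima and positive multiples. It contains $|da\wedge db|$, and $J_\pi$ for every linear map $\pi$. The next lemma is the classical projection argument.

\begin{lemma}\label{le:ell}
If $\Phi$ is a projection integrand and $c>0$, there is a real analytic elliptic integrand $F$ on $G(n,2)$ such that $\Phi<F<\Phi+c$. It is the restriction of a norm on $\Lambda_2\R^n$.
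\end{lemma}
\begin{proof}
Let $D$ and $S$ be as in Definition~\ref{def:ell}, and let $\pi:\R^n\to\R^2$ be linear and injective on $D$. Then $\pi(S)\supset\pi(D)$. Otherwise, composing $\pi$, a radial projection onto $\pi(\partial D)$, and $(\pi|_D)^{-1}$, we would get a Lipschitz retraction of $S\cup\partial D$ onto $\partial D$, and we could extend it to $\R^n$. So $\int_SJ_\pi\geq\int_DJ_\pi$ for all $\pi$. Since $D$ is flat, it follows that $\int_S\Phi\geq\int_D\Phi$.

The function $\Phi$ extends to a seminorm, hence is continuous. We take
\[
F(P)=\frac c2+\int_{SO(n)}\Phi(OP)\,k(O)\,dO,
\]
where $k\geq0$ is real analytic, has integral $1$, and is sufficiently concentrated near the identity.
\end{proof}

We denote by $\Sc$ the oriented unit circle of $\CC\times\{0\}\subset\CC^2$.

\begin{lemma}\label{le:curve}
Let $S$ be an integral $1$-cycle in a Euclidean space.
\begin{enumerate}
\item If $\psi$ is a Lipschitz function and $\int_{E_S}|d\psi|\leq l$, then every interval longer than $l$ contains a $t$ such that $S\res\{\psi<t\}$ is a cycle.
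\item If $\pi$ is an orthogonal projection and $\int_{E_S}|d\pi|\leq l$, with $l>0$, then $S$ is a finite sum of cycles $S\res\pi^{-1}(Q)$, where the $Q$ are disjoint cubes of side $2l$. Moreover $S=\partial R$ with $\Size(R)\leq C\Size(S)^2$.
\item Suppose that the space is $\CC^2$ and $E_S\subset E'\cup E''$, where $E'$ and $E''$ have lengths $l'$ and $l''$, $E'$ lies within distance $\delta>0$ of $\Sc$, and $\delta+l''\leq1/200$. Then $S=k\,\Sc+\partial R$, with $k\in\Z$ and $\Size(R)\leq C(\delta l'+l''^2)$. If $k\neq0$, then $l'+l''>6$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\psi(E_S)$ has measure at most $l$, and almost every slice at another level is zero. This gives (1). For the same reason we can translate a grid of side $2l$ so that all the slices by its walls are zero. Taking $\pi={\rm id}$ and a cone in each cube, we get the rest of (2).

If $l'\leq l''$, then (3) follows from (2), with $k=0$. Otherwise we apply (1) to $\max(\dist(\cdot,\Sc),\delta)$ and split $S$ at a level $t\in(\delta,2\delta+l'')$. The outer cycle lies in $E''$, and we fill it by (2). We move the inner one along segments to its nearest point projection on $\Sc$, which is $k\,\Sc$ by the constancy theorem. The homotopy has size at most $C\delta l'+C(\delta+l'')l''$, and $\delta l''\leq\delta l'$. The projection multiplies lengths by at most $100/99$, which gives the last assertion.
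\end{proof}

We now construct the singular map. We write $z=(z_1,z_2)=re^{i\theta}$, and $B_r$ for the open disk of radius $r$ centered at $0$. A map $g$ is \emph{equivariant} if $g(8z)=8g(z)$. Cover $\{1/4\leq|z|\leq2\}$ by finitely many open disks $\Delta_a$ of radius $\rho_0=1/100$, with centers $\mathsf z_a$ in this ring. For each $a$, the disks $8^k(3\Delta_a)$, $k\in\Z$, are disjoint; here $3\Delta_a$ is the concentric disk of radius $3\rho_0$. We define smooth equivariant maps $P_a,Q_a,H_a$ on $\R^2\sm\{0\}$.
\begin{itemize}
\item $P_a(z)=\varphi_a(z)z$, where $(\varphi_a)$ is a smooth partition of unity with $\varphi_a(8z)=\varphi_a(z)$ and $\{\varphi_a>0\}=\bigcup_k8^k\Delta_a$.
\item $Q_a(z)=\mathsf z_a+\varrho(|z-\mathsf z_a|)\frac{z-\mathsf z_a}{|z-\mathsf z_a|}$ on $3\Delta_a$, and $Q_a(z)=z$ outside $\bigcup_k8^k(2\Delta_a)$. Here $\varrho$ is smooth, $\varrho=0$ on $[0,\rho_0]$, $\varrho'>0$ on $(\rho_0,+\infty)$, and $\varrho(t)=t$ for $t\geq2\rho_0$.
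\item $H_a(z)=(z_1^2/2,\ z_1z_2,\ z_2^2/2)$ on $2\Delta_a$, and $H_a$ is supported in $\bigcup_k8^k(3\Delta_a)$.
\end{itemize}
The matrix $DQ_a$ is symmetric. It is zero on the closed disks $8^k\overline{\Delta}_a$, and positive definite elsewhere.

Let $g:\R^2\sm\{0\}\to\R^6$ be smooth and equivariant, with $\|g\|\leq1$, where $\|g\|$ is its $C^3$ norm on $\{1/8\leq|z|\leq4\}$. It will be chosen later. Set
\[
u_0=\big((P_a,Q_a,H_a)_a,\ g\big):\R^2\to\R^p,\qquad u_0(0)=0,\qquad \K=Du_0(\R^2\sm\{0\}).
\]
The map $u_0$ is Lipschitz and $\K$ is compact. A constant is \emph{universal} if it depends neither on $g$ nor on the parameters introduced below; a plain $C$ denotes such a constant.

A \emph{copy} of $u_0$ is a map $z\mapsto b+\rho\,u_0((z-a)/\rho)$, with $a\in\R^2$, $b\in\R^p$ and $\rho>0$. The tangent space to the family of copies at $u_0$ is
\[
\mathcal N=\{b-Du_0\,a+\rho(u_0-Du_0\,z)\;;\;a\in\R^2,\ b\in\R^p,\ \rho\in\R\}.
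\]
Let $\Pi_z$ be the orthogonal projection of $\R^{p\times2}$ onto the orthogonal complement of $\{D^2u_0(z)s\,;\,s\in\R^2\}$. A \emph{null Lagrangian} is an affine function of the entries and of the $2\times2$ minors of a matrix in $\R^{p\times2}$.

\begin{lemma}\label{le:clock}
\begin{enumerate}
\item There are linear combinations $q_z$ of $2\times2$ minors, smooth in $z\neq0$ and independent of $g$, such that $q_{8z}=q_z$ and
\[
q_z(X)\geq|X|^2+|\Pi_zX|\quad\text{for }X=A-Du_0(z),\ A\in\K.
\]
\item If $A\notin\K$, some null Lagrangian is positive at $A$ and negative on $\K$.
\item If $u$ is Lipschitz on $B_2$, $Du\in\K$ a.e., and $u=u_0$ on $B_2\sm B_1$, then $u=u_0$.
\item Let $\Omega$ be a round annulus with $0\notin\overline\Omega$, and $t\in\{3/2,2\}$. Then
\[
\inf_{\nu\in\mathcal N}\|v-\nu\|_{W^{1,t}(\Omega)}\leq C_\Omega\|\Pi_zDv\|_{L^t(\Omega)}\quad\text{for }v\in W^{1,t}(\Omega;\R^p).
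\]
The constant is independent of $g$, and uniform on compact families of annuli.
\end{enumerate}
\end{lemma}
\begin{proof}
On $2\Delta_a$ the rows of $DH_a$ are
\begin{equation}\label{eq:rows}
(z_1,0),\qquad(z_2,z_1),\qquad(0,z_2).
\end{equation}
Let $q'_a$ be the sum of the minors formed by the rows $1,2$ and by the rows $2,3$ of the $H_a$-block. Its value on \eqref{eq:rows} is $|z|^2$. Let $q_a''$ be the determinant of the $Q_a$-block.

(1) Let $z\in\Delta_a$ and $X=Du_0(z')-Du_0(z)$. If $z'\in2\Delta_a$, then $q_a''(X)\geq0$, $q'_a(X)=|z-z'|^2$, and $|X|^2+|\Pi_zX|\leq C|z-z'|^2$. If no $8^kz'$ lies in $2\Delta_a$, then $q_a''(X)=1$. So we can take $q_z=\sum_a\varphi_a(z)(C_1q_a'+C_2q_a'')$ with $1\ll C_1\ll C_2$.

(2) If no such function exists, then by separation the entries and minors of $A$ are the averages of those of $Du_0$ for some probability measure. The minors formed by a row of $DP_a$ and a row of $DQ_a$ vanish identically. Hence, if the $Q_a$-block of $A$ is invertible, its $P_a$-block is zero. But the sum of the $P_a$-blocks is the identity. So some $Q_a$-block is singular, and the measure can be taken on $\overline\Delta_a$. Now $q_a'$ shows that the average of $|z|^2$ is the squared norm of the average of $z$. The measure is a Dirac mass, and $A\in\K$.

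(3) Denote by $P,Q,H$ the components of $u$ that correspond to $P_a,Q_a,H_a$. Since $dP\wedge dQ=0$ a.e., and $|P|\,DQ=0$ near $\partial B_{3/2}$,
\[
\int_{B_{3/2}}|P|^2\det DQ=\int_{B_{3/2}}d(|P|^2Q^1)\wedge dQ^2=0.
\]
So, a.e.\ on the open set $O=\{P\neq0\}$, we have $Du(z)=Du_0(\zeta(z))$ with $\zeta(z)\in\overline\Delta_a$. The rows of $DH$ are curl free, so \eqref{eq:rows} shows that
\begin{equation}\label{eq:three}
\partial_2\zeta_1,\qquad\partial_1\zeta_2,\qquad\partial_1\zeta_1-\partial_2\zeta_2
\end{equation}
vanish. All second derivatives of $\zeta$ are combinations of derivatives of \eqref{eq:three}, so $\zeta$ is affine on each component of $O$.

Suppose that $u=u_0$ on a small disk in $\Delta=8^k\Delta_a\cap B_2$. On the component of $O\cap\Delta$ that contains it we get $\zeta=8^{-k}z$, hence $u=u_0$. This component is closed in $\Delta$, because $P_a\neq0$ on $\Delta$. So $u=u_0$ on $\Delta$. The sets $\Delta$ cover the connected set $B_2\sm\{0\}$, and (3) follows.

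(4) We use the Ne\v{c}as inequality \cite{AG}: on a bounded connected Lipschitz domain, $\inf_{c\in\R}\|\phi-c\|_{W^{k,t}}\leq C_\Omega\|\nabla\phi\|_{W^{k-1,t}}$ for $k\in\Z$ and $1<t<\infty$. Write $Dv=D^2u_0\,\zeta+e$, with $e=\Pi_zDv$. Taking the curl of the $H_a$-rows and using the partition of unity, we bound \eqref{eq:three} in $W^{-1,t}$, and then $D^2\zeta$ in $W^{-2,t}$, by $C_\Omega\|e\|_t$. So $\zeta$ is within $C_\Omega\|e\|_t$ of an affine field in $L^t$. By the bound on \eqref{eq:three}, we may take this field of the form $a+\rho z$. Since $D^2u_0\,(a+\rho z)$ is the gradient of an element of $\mathcal N$, the Poincar\'e inequality ends the proof.
\end{proof}

In the next lemma, $f_1$ is stiff over the ring $\{1/2\leq|z|\leq2\}$ and does not see the ring $\{1/4<|z|<1/2\}$.

\begin{lemma}\label{le:f}
There is a universal $c_0>0$ such that, if $\|g\|\leq c_0$, there are functions $0\leq f_1\leq f_2$ on $\R^{p\times2}$ with the following properties. Each is the supremum of a universally bounded family of null Lagrangians. The zero set of $f_2$ is $\K$, and $f_1$ vanishes near $Du_0(z)$ when $1/4<|z|<1/2$. For $|A|\leq R$ and $X=A-Du_0(z)$, we have $f_2(A)\leq C_R\dist(A,\K)^2$ and
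\begin{align}
|X|^2&\leq4q_z(X)+C_Rf_i(A),\label{eq:a}\\
|\Pi_zX|&\leq C_R\sqrt{f_i(A)}+C|X|^2.\label{eq:b}
\end{align}
Here $z\neq0$ is arbitrary if $i=2$, and $1/2\leq|z|\leq2$ if $i=1$. The constant $C_R$ depends only on $R$.
\end{lemma}
\begin{proof}
Put $n_z(A)=|\Pi_zX|-q_z(X)$ and $d=\dist(A,\K)$. By Lemma~\ref{le:clock}(1), $n_z\leq-|X|^2$ on $\K$, and $q_z(X)\geq\frac12|X|^2-Cd^2$ for all $A$. For small $X$ we have $d\leq|\Pi_zX|+C|X|^2\leq n_z(A)+C|X|^2$. So there are universal $c_1,c_2>0$ such that
\[
|X|^2\leq4q_z(X)+C\max(n_z(A),0)^2\quad\text{if }|X|\leq c_1\text{ or }d\leq c_2.
\]
We take $c_2$ so small that $n_z(A)>0$ when $0<d\leq c_2$ and $Du_0(z)$ is a nearest point to $A$; this is possible because then $\Pi_zX=X$.

Apply Lemma~\ref{le:clock}(2) with $g=0$, together with compactness, and use linear functions for large $A$. We get a maximum $f_3$ of $0$ and finitely many null Lagrangians, which vanishes near the corresponding set $\K$ and is at least $1$ outside its $c_2/2$-neighborhood. If $\|g\|\leq c_0$ and $c_0$ is small, then $f_3=0$ for $d\leq c_0$, and $f_3\geq1$ for $d\geq c_2$. Set
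\[
f_i(A)=f_3(A)+\sup_z\ \sup_{0\leq t\leq1}\big(t\,n_z(A)-t^2/2\big),
\]
with $z$ in the range given in the statement. For $|A|\leq R$ the inner supremum is comparable to $\max(n_z(A),0)^2$, and the $n_z$ are uniformly Lipschitz. All the assertions follow.
\end{proof}

From now on $\|g\|\leq c_0$, and $f=f_1+\kappa f_2$, where $0<\kappa\leq1$. Our ambient space is
\[
\R^n=\R^2\times\R^p\times\CC^2,\quad\text{with coordinates }(z,x,w).
\]
If a plane is a graph over $\R^2$, we call \emph{slope} the $x$-part $A\in\R^{p\times2}$ of its gradient. Let $R_0$ be a universal constant such that $|A|\leq R_0-1$ on $\K$.

\begin{lemma}\label{le:F0}
There are a universal $N\geq1$ and a projection integrand $F_0$ such that $C^{-1}J_{(z,x)}\leq F_0\leq CJ_{(z,x)}$, and
\[
F_0\geq(N+f(A))J_z\quad\text{on planes of slope }A,\text{ with equality if }|A|\leq R_0.
\]
\end{lemma}
\begin{proof}
For $\pi_L=z+Lx$ we have $J_{\pi_L}=|\det({\rm Id}+LA)|J_z$. If $L$ is small, the determinant is positive for $|A|\leq R_0$. A matrix $L$ with a single nonzero entry $\pm t$ gives $1\pm tA_{ki}$. Take now $L$ with one entry $\pm t$ in each of its two rows. The average of the determinants for $L$ and $-L$ is $1\pm t^2\mu(A)$, where $\mu$ is any prescribed minor.

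Write $f=\sup\ell$, with $\ell$ in a bounded family of null Lagrangians. If $N$ is large, each $N-1+\ell$ is therefore a sum $\sum_b t_b\det({\rm Id}+L_bA)$, with $L_b$ small, $t_b\geq0$ and $\sum t_b\leq C$. We set
\[
F_0=\sup_\ell\sum_bt_bJ_{\pi_{L_b}}+\max\big(J_z,\ J_{(z,x)}/R_1\big),
\]
where $R_1$ is so large that the maximum is $J_z$ for $|A|\leq R_0$.
\end{proof}

The point of the following rigidity estimate is that the constant in \eqref{eq:rig} does not depend on $\kappa$.

\begin{lemma}\label{le:rig}
Fix $g$ and $\kappa$. Let $u_j:B_2\to\R^p$ be Lipschitz with a universal constant. Suppose that $u_j\to u_0$ in measure on $B_2\sm B_1$, and $\int_{B_2}f(Du_j)\leq e_j$, where $0<e_j\to0$. Then $u_j\to u_0$ uniformly and in $W^{1,2}(B_2)$.

Along a subsequence, there are copies $u_j'$, with parameters $(a,b,\rho)\to(0,0,1)$, such that $v_j=(u_j-u_j')/\sqrt{e_j}$ is bounded in $W^{1,2}(\{1/16<|z|<3/2\})$, and
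\begin{equation}\label{eq:rig}
\limsup_{j\to\infty}\|v_j\|_{W^{1,2}(\Omega')}\leq C\quad\text{for all }\Omega'\Subset\{1/2<|z|<1\}.
\end{equation}
\end{lemma}
\begin{proof}
Minors are weakly continuous, and $f_2$ is a convex function of entries and minors. So every uniform limit $u$ of a subsequence satisfies $f_2(Du)=0$, and $u=u_0$ by Lemma~\ref{le:clock}(3).

Let $u'$ be a copy close to $u_0$, and put $v=u_j-u'$ and $\epsilon=(e_j/\kappa)^{1/2}$. We use \eqref{eq:a} and \eqref{eq:b} at the point $(z-a)/\rho$. Multiply \eqref{eq:a} by $\phi^2$, where $\phi$ is a cutoff function supported away from $0$, and integrate the minors by parts. We get
\begin{equation}\label{eq:cacc}
\|\phi Dv\|_2\leq C\epsilon+C'\|(\phi+|\nabla\phi|)v\|_2,
\end{equation}
where $C'$ depends on the distance from the support to $0$. With $u'=u_0$, this and the Lipschitz bound give the convergence in $W^{1,2}$.

Let $\Omega_t=\{1/16-t<|z|<3/2+t\}$ for $0\leq t\leq1/32$. Suppose that $\|v\|_{W^{1,2}(\Omega_t)}\leq\lambda$, where $\epsilon\leq\lambda\ll1$. Since $Dv$ is bounded, \eqref{eq:b} gives $\|\Pi Dv\|_{L^{3/2}(\Omega_t)}\leq C(\epsilon+\lambda^{4/3})$. By Lemma~\ref{le:clock}(4), rescaled to $u'$, and the Sobolev inequality, $v$ is within $C(\epsilon+\lambda^{4/3})$ in $L^2$ of a tangent vector to the family of copies. This vector has norm at most $C\lambda$. Changing the parameters by at most $C\lambda$, we thus find a copy $u''$ with $\|u_j-u''\|_{L^2(\Omega_t)}\leq C(\epsilon+\lambda^{4/3})$. By \eqref{eq:cacc},
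\[
\|u_j-u''\|_{W^{1,2}(\Omega_{t-t'})}\leq\lambda/2\quad\text{for }t'=C(\epsilon/\lambda+\lambda^{1/3}).
\]
We start from $u'=u_0$ and $t=1/32$, and repeat this as long as $\lambda\geq C_3\epsilon$. If $C_3$ and $j$ are large, the sum of the losses $t'$ is less than $1/32$. We end with copies $u_j'$ for which $v_j$ is bounded in $W^{1,2}(\Omega_0)$.

Let $v_\infty$ be a weak limit of $v_j$, and $\Omega=\{1/2<|z|<1\}$. On compact subsets of $\Omega$, \eqref{eq:b} with $i=1$ gives
\[
|\Pi Dv_j|\leq C\big(f_1(Du_j)/e_j\big)^{1/2}+C\sqrt{e_j}\,|Dv_j|^2 .
\]
The last term tends to $0$ in $L^1$, so $\|\Pi_zDv_\infty\|_{L^2(\Omega)}\leq C$. By Lemma~\ref{le:clock}(4), after changing the parameters of $u_j'$ by $O(\sqrt{e_j})$, we have $\|v_\infty\|_{W^{1,2}(\Omega)}\leq C$. Finally, if $\phi\in C_c^\infty(\Omega)$ and $0\leq\phi\leq1$, then \eqref{eq:a} with $i=1$ and the convergence of minors in the sense of distributions give
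\[
\limsup_{j\to\infty}\int\phi|Dv_j|^2\leq4\int\phi\,q_z(Dv_\infty)+C\leq C.\qedhere
\]
\end{proof}

For $U\subset\R^2$ we write $T|U=T\res z^{-1}(U)$ and $E|U=E\cap z^{-1}(U)$. We say that $T$ \emph{covers} $B_2$ if $(\partial T)|B_2=0$ and $z_\#(T|B_2)$ is the disk $B_2$ with multiplicity one. In this case
\begin{equation}\label{eq:mu}
\mu(U)=\F_0(E_T|U)-N|U|
\end{equation}
is a nonnegative measure on $B_2$. Here and below, $\F_i$ is the integral of $F_i$.

\begin{lemma}\label{le:graph}
Suppose that the integral current $T$ covers $B_2$, and let $E=E_T|B_2$.
\begin{enumerate}
\item For each linear function $\psi$ on $\R^n$ there is $\tilde\psi\in BV(B_2)$ such that $|D\tilde\psi|(U)\leq\int_{E|U}|d\psi\wedge dz|$. For a.e.\ $z$ over which $E$ has only one point, $\tilde\psi(z)$ is the value of $\psi$ at this point.
\item There are a Borel set $\GG\subset B_2$ and a $C$-Lipschitz map $u:B_2\to\R^p$ such that
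\[
|B_2\sm\GG|+\int_{B_2}f(Du)+\int_{E|(B_2\sm\GG)}J_{(z,x)}\leq C\mu(B_2).
\]
Over each $z\in\GG$, the set $E$ has exactly one point $(z,u(z),w(z))$. There $T$ has multiplicity one, and its tangent plane is a positively oriented graph, with gradient $(Du(z),\nabla w(z))$ for some matrix $\nabla w(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a.e.\ $t$, the current $z_\#(T\res\{\psi>t\})$ is given in $B_2$ by an integer valued $BV$ function, whose jump set lies in $z(E\cap\{\psi=t\})$. Let $O_t$ be the set where this function is odd. Its perimeter in $U$ is at most $\int_{(E|U)\cap\{\psi=t\}}|dz|$. By the coarea formula, (1) holds with
\[
\tilde\psi=\int_0^\infty1_{O_t}\,dt-\int_{-\infty}^0(1-1_{O_t})\,dt .
\]

By Lemma~\ref{le:F0}, $\int_{E|U}J_{(z,x)}\leq C(|U|+\mu(U))$, so $|D\tilde x|\leq C(dz+\mu)$. The usual maximal function estimate \cite[Theorem 5.34]{AFP} shows that, up to a null set, $\tilde x$ is $C$-Lipschitz on the set where the maximal function of $\mu$ is at most $1$. The complement of this set has measure at most $C\mu(B_2)$, and so has the set over which $E$ has several points. We remove these sets and a null set to get $\GG$, and we extend $\tilde x|_\GG$ to get $u$. Finally $\int_\GG f(Du)\leq\mu(B_2)$ by Lemma~\ref{le:F0}, and $f(Du)\leq C$ elsewhere.
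\end{proof}

Next we define the telescope. Let $\mathsf s$ be a smooth function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,+\infty)$, and strictly increasing in between. Put $\mathsf a=\mathsf s(8r-3)$, $\mathsf b=\mathsf s(8r-2)$, and
\[
Y(r,t)=\begin{cases}
(e^{it},\,0),&1/2\leq r\leq2,\\
\big(\mathsf a\,e^{it},\,(1-\mathsf a)e^{1024it}\big),&3/8\leq r\leq1/2,\\
\big((1-\mathsf b)e^{it}/8,\ \mathsf b\,e^{it}\big),&1/4\leq r<3/8.
\end{cases}
\]
Extend this by $Y(8r,t)=8Y(r,t)$, and let $Y\subset(0,+\infty)\times\CC^2$ be the set of all points $(r,Y(r,t))$. Away from the radii $r=3\cdot8^k$, it is a smooth embedded surface with coordinates $(r,t)$. We call the curves $t={\rm const}$ its \emph{meridians}.

We shall use the parameters
\[
I,\quad\eta,\quad\delta,\quad J,\quad\beta,\quad\Lambda,\quad\sigma,\quad M,\quad\tau,\quad\eps .
\]
They are chosen in this order, each depending on the previous ones. The numbers $I,J,\Lambda,M$ are large, and the others are small and positive. We take $I$ to be an integer, and put
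\[
\kappa=2^{-I-2},\qquad\eta'=\eta/1000,\qquad\alpha=\sigma/8 .
\]
We require that $\kappa J\in\Z$ and $8^{iM}=1$. Constants $C_\eta,C_\delta,C_J$ may depend on the indicated parameter and on the previous ones.

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta(r+1)=\vartheta(r)+2\pi$, $\vartheta=0$ near $0$, and $\vartheta=\pi$ on $[0.004,0.996]$. For $1/4\leq r\leq2$, put
\[
\gamma_0(r)=Y(r,0),\qquad\gamma_J(r)=Y(r,\vartheta(Jr)).
\]
These extend to smooth equivariant maps; $\gamma_J$ is the helix. For $0<\theta<2\pi$, put
\[
W(re^{i\theta})=\mathsf s(2-\theta)\gamma_J(r)+(1-\mathsf s(2-\theta))\gamma_0(r).
\]
So $W$ jumps across the positive axis, $|DW|\leq C_J$, and $|\partial_\theta W|\leq Cr$. Let $W_0$ be a smooth equivariant map on $\R^2\sm\{0\}$ that agrees with $W$ outside the sector $0\leq\theta\leq\alpha$.

Let $\chi$ be smooth and $2\pi$-periodic, with $|\chi'|\leq2$, $\chi=0$ on $[-\alpha,\alpha]$, and $\chi=\sin(\theta/2)$ on $[2\alpha,2\pi-2\alpha]$. Put $y_0=\Lambda\chi(\theta)r^{1+iM}\in\CC$. For a real covector $\zeta$,
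\begin{equation}\label{eq:y}
|dy_0\wedge\zeta|^2=\Lambda^2|d(r\chi)\wedge\zeta|^2+\Lambda^2M^2\chi^2|dr\wedge\zeta|^2 .
\end{equation}
We now choose $g=\tau\,(y_0,W_0)$, with $\tau$ so small that $\|g\|\leq c_0$. Let $(y,\bar w):\R^n\to\CC\times\CC^2$ be $\tau^{-1}$ times the last six coordinates of $x$. Thus $(y,\bar w)=(y_0(z),W_0(z))$ when $x=u_0(z)$. Define the projection integrands
\[
F_1=J_{(z,w)}+|dy\wedge d(w-\bar w)|,\qquad F_\eps=F_0+\eps F_1,
\]
and write $\A(E)=\int_EJ_{(z,w)}$.

Our model is the set $\Sigma=\Sigma^1\cup\Sigma^2$, where
\[
\Sigma^1=\{(z,u_0(z),W(z))\},\qquad\Sigma^2=\{(z,u_0(z),w)\;;\;z=(r,0),\ (r,w)\in Y\}.
\]
On $\Sigma$ we have $dy\wedge d(w-\bar w)=0$, and on $\Sigma^2$ we have $J_{(z,x)}=0$. Hence
\[
\F_\eps(\Sigma|U)=N|U|+\eps\A(\Sigma|U),\qquad\A(\Sigma|B_2)\leq C_J,\qquad\A(\Sigma^2|B_2)\leq C .
\]

We shall need the following \emph{model fillings}. In $(z,w)$-space, place $Y$ over the positive axis. Consider a cycle made of the graph of $W$ over $\partial B_r$ and of a chain of arcs in the section of $Y$ at radius $r$. Subtract the boundary of the graph of $W$ over $B_r$. What remains is a cycle in $Y\cup\{0\}$. We push it along the meridians to radii at most $r_0$, and then take a cone with vertex $0$. So the original cycle bounds an integral current made of the graph of $W$, a current carried by $Y$ with radii in $[r_0,r]$, and a cone of size at most $C_Jr_0^2$ lying over $[0,r_0]$. Here $r_0>0$ is as small as we wish.

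\begin{definition}\label{def:good}
An integral $2$-current $T$ is \emph{good} if
\begin{enumerate}
\item $T$ covers $B_2$, and $\F_\eps(T|B_2)\leq\F_\eps(\Sigma|B_2)+\eta\eps$;
\item for all $z\in B_2\sm B_1$ outside a set of measure $\eps^{1/4}$, the set $E_T$ has a point $(z,x,w)$ with $|x-u_0(z)|\leq\eps^{1/4}$;
\item for at least half of the points $z\in B_2\sm B_1$, it has a point $(z,x,w)$ with $|w-W(z)|\leq\beta/2$.
\end{enumerate}
It is \emph{almost minimal} if
\[
\F_\eps(T|U)\leq\F_\eps(R)+\eps^2(\Size(R)+1)
\]
whenever $U\subset B_{3/4}$ is a disk and $R$ is an integral current with $\partial R=\partial(T|U)$.

Let $d_T$ be the multiplicity function, on $(1,2)\times(\R/2\pi\Z)$, of the current
\[
(|z|,\arg w_1)_\#\big(T\res\{1<|z|<2,\ |w_1|>1/2\}\big).
\]
The \emph{level} $\lev(T)$ is the largest integer $k$ such that $d_T\geq k$ on at least half of this cylinder.
\end{definition}

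Notice that $\lev(T)\leq\M(T)$, since the map has Jacobian at most $2$.

\begin{proposition}\label{prop:step}
The parameters $I,\dots,\tau$ and a constant $C_*\geq1$ can be chosen so that the following holds for all small $\eps$. If $T$ is good and almost minimal, then
\begin{equation}\label{eq:low}
\A(T|B_1)\geq\A(\Sigma|B_1)-\eta ,
\end{equation}
and there is a homothety $h$ of $\R^n$, with ratio in $[1,16]$, such that $h^{-1}(\{|z|<2\})\subset\{|z|<3/4\}$, the current $h_\#T$ is good, and
\[
\lev(h_\#T)\geq1024\lev(T)-C_* .
\]
\end{proposition}
\begin{proof}
It is enough to consider a sequence $\eps\to0$, with corresponding currents $T$, and to prove the conclusions along a subsequence. We omit the index; $o(1)$ and $O(\eps)$ refer to this limit, the other parameters being fixed. Let $E,\mu,\GG,u$ and $w(z)$ be as in \eqref{eq:mu} and Lemma~\ref{le:graph}. Since $T$ is good,
\begin{equation}\label{eq:energy}
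\eps^{-1}\mu(B_2)+\F_1(E)\leq\A(\Sigma|B_2)+\eta\leq C_J .
\end{equation}
By Lemmas~\ref{le:graph} and~\ref{le:rig}, $|B_2\sm\GG|\to0$, and $u\to u_0$ uniformly and in $W^{1,2}$. In this proof, the \emph{length} of a $1$-rectifiable subset of $\R^n$ means the integral of $|d(z,w)|$ over it.

\medskip\noindent\emph{Step 1. The graph of $W$ is in place.}
Let $\psi$ be a real component of $w-\bar w$. The functions $\tilde\psi$ are bounded in $BV$, by Lemma~\ref{le:graph}, \eqref{eq:energy} and Definition~\ref{def:good}(3). We may suppose that they converge in $L^1$ to some $\omega$. We claim that
\begin{equation}\label{eq:omega}
\int_{B_2}|dy_0\wedge d\omega|\leq C_J .
\end{equation}

For a.e.\ $t$, the sets $O_t$ from the proof of Lemma~\ref{le:graph} converge in measure to $\{\omega>t\}$. Fix $\lambda>0$, and consider the image of $(T|B_2)\res\{\psi>t\}$ under $(\lambda z,y)$, reduced modulo $2$. Up to mass $O(\eps)$, it is the image of $O_t$ under $z\mapsto(\lambda z,y(u(z)))$. So it converges, in the flat norm modulo $2$, to the image of $\{\omega>t\}$ under the bilipschitz map $(\lambda z,y_0)$. Mass modulo $2$ is at most the size, and is lower semicontinuous on open sets under flat convergence (\cite{Fle}, \cite[4.2.26]{Fed}). Applying this to the boundaries, we get
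\[
\int_{B_2\cap\partial^*\{\omega>t\}}|dy_0|\leq\liminf\int_{E\cap\{\psi=t\}}(\lambda|dz|+|dy|).
\]
We integrate in $t$, use Fatou's lemma and \eqref{eq:energy}, and let $\lambda\to0$. This proves \eqref{eq:omega}.

Let now $\omega$ denote the vector formed by the four limits, and let $c(r)$ be its mean over $1<\theta<2$. Put $\Omega=B_2\cap\{2\alpha<\theta<2\pi-2\alpha\}$. Then $w(z)-W(z)\to\omega$ in measure on $\Omega$. By \eqref{eq:y} and \eqref{eq:omega},
\[
\int_\Omega|\omega-c(r)|\,dr\,d\theta\leq\frac{C_J}{\alpha\Lambda M},\qquad\int_0^2r\,|dc|\leq\frac{C_J}{\Lambda}.
\]
If $\Lambda$ is large, there is a constant vector $\bar c$ such that $|c(r)-\bar c|\leq\beta/100$ for $r\geq\beta$. If $M$ is large,
\begin{equation}\label{eq:ang}
\text{$z\in\GG$ and $|w(z)-W(z)-c(r)|\leq\sigma$ on $\Omega$, outside a set of measure $\sigma\kappa/500$.}
\end{equation}
We take $\sigma\leq\beta/100$. Definition~\ref{def:good}(3) then gives $|\bar c|\leq0.6\beta$.

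On $\GG$ we also have $\int|D(y\circ u)\wedge(\nabla w-D(\bar w\circ u))|\leq C_J$. Here $D(y\circ u)\to Dy_0$ and $D(\bar w\circ u)\to DW_0$ in measure. By \eqref{eq:y}, $|dy_0\wedge\zeta|\geq C^{-1}\Lambda\min(|\chi|,|\chi'|)|\zeta|$, and this minimum is at least $\beta/C$ outside a set of measure $\beta/4$. So, if $\Lambda$ is large, the set
\[
\GG'=\{z\in\GG\;;\;|w(z)-W(z)|\leq\beta,\ |\nabla w(z)-DW(z)|\leq\beta\}
\]
satisfies $|B_2\sm\GG'|\leq\beta$.

Put $\Er=E|\GG'$. Let $\En$ be the set of points of $E\sm\Er$ with $\dist((|z|,w),Y)<\delta$, and let $\Ef$ be the rest of $E$. If $\beta$ is small, then for every ring $U=\{r_1<|z|<r_2\}$, $0\leq r_1<r_2\leq2$,
\begin{equation}\label{eq:reg}
\A(\Er|U)\geq\A(\Sigma^1|U)-\eta' .
\end{equation}
In particular
\begin{equation}\label{eq:apriori}
\A(E\sm\Er)\leq C,\qquad\int_{E\sm\Er}J_z\leq2\beta .
\end{equation}

\medskip\noindent\emph{Step 2. The telescope is paid for.}
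We shall show that, for the same rings,
\begin{equation}\label{eq:near}
\A(\En|U)\geq\A(\Sigma^2|U)-\eta' .
\end{equation}
Choose finitely many compact intervals in $(0,2)$ that avoid the singular radii, so that the part $Y'$ of $Y$ over them misses at most $\eta'/2$ of the area of $Y\cap\{r<2\}$. If $\delta$ is small, the nearest point projection onto $Y$ is smooth in the $\delta$-neighborhood of $Y'$, with derivative at most $1+C_\eta\delta$. Let $\mathsf p$ be its composition with $(|z|,w)$.

By \eqref{eq:apriori}, we can choose generic levels $\theta_+\in(1/2,1)$, $\theta_-\in(-1,-1/2)$ and $\delta'\in(\delta/2,\delta)$ with the following properties, over the radii that we consider. The slices of $E\sm\Er$ by $\{\theta=\theta_\pm\}$ and by $\{\dist((|z|,w),Y)=\delta'\}$ have length at most $C_\delta$. On the slice of $E\sm\Er$ by $\{\theta=\theta_+\}$, we have $\int|dr|\leq C_\delta\beta$. Let $d(r,t)$ be the multiplicity, in the interior of $Y'$, of
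\[
\mathsf p_\#\big(T\res\{\theta_-<\theta<\theta_+,\ \dist((|z|,w),Y)<\delta'\}\big).
\]

Along almost every meridian, $d$ jumps only where the image of one of the three slices of $E$ crosses it. In our sector $\Er$ lies within $\beta$ of $Y$, so it misses the third slice. We call a crossing \emph{ordinary} if it comes from $\Er\cap\{\theta=\theta_+\}$ and $t$ increases with $r$ there. At all ordinary crossings the contribution to the jump is $1$, with the same sign. We call the other crossings \emph{exceptional}, and denote their number by $n(t)$. On $\Er$, the derivative of $t\circ\mathsf p$ with respect to $r$ is at least $-C_J\beta$ when $\theta=\theta_+$, and at most $C_J\beta$ in absolute value when $\theta=\theta_-$. Therefore
\[
\int_0^{2\pi}n(t)\,dt\leq C_\delta+C_J\beta\leq 2C_\delta .
\]

Cut the radii into consecutive \emph{windows}, on each of which the helix makes three turns. Their lengths lie between $1/(C_\eta J)$ and $3/J$. We ignore the windows within $2\delta$ of an end of $Y'$, whose total length is at most $C_\eta\delta$. We also ignore those over which $(E\sm\Er)\cap\{\theta=\theta_+\}$ has length more than $\delta/10$; there are at most $C_\delta$ of them.

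In any other window, choose two generic radii near the ends, for which $re^{i\theta_+}\in\GG'$, and between which the helix makes at least two turns. The slice of $T$ by $\{\theta=\theta_+\}$ between these radii has a boundary made of two points. So it contains an arc joining them \cite[4.2.25]{Fed}. Along this arc,
\[
|w-\gamma_J(r)|\leq\delta/10+C_J\beta<\delta/2 .
\]
Its image under $\mathsf p$ thus follows the helix and crosses every meridian. If such a crossing is ordinary, its radius is within $2\beta$ of the window.

So, on almost every meridian, all but $n(t)$ of these windows produce an ordinary crossing. Between two exceptional crossings $d$ is monotone, and its zero set is an interval with no ordinary crossing inside. Such an interval meets at most four of the windows that produce one. Integrating in $t$, we get
\[
\Hm^2(Y'\cap\{d=0\})\leq C_\eta\delta+C_\delta/J .
\]

Almost every point where $d\neq0$ is the image of a point of $\Er\cup\En$ in our sector. The image of $\Er$ has area at most $C_J\beta$, because $\partial_\theta W=0$ there. Since $\mathsf p$ changes radii by at most $\delta$, we get \eqref{eq:near} with an error at most $\eta'/2+C_\eta\delta+C_\delta/J+C_J\beta\leq\eta'$.

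Now \eqref{eq:low} follows from \eqref{eq:reg} and \eqref{eq:near}. Comparing them with \eqref{eq:energy}, we also get
\begin{equation}\label{eq:small}
\mu(B_2)\leq2\eta\eps,\qquad\A(\Ef)\leq2\eta,\qquad\A((E\sm\Er)|U)\leq\A(\Sigma^2|U)+2\eta .
\end{equation}

\medskip\noindent\emph{Step 3. Choice of a slice.}
By \eqref{eq:small}, we can apply Lemma~\ref{le:rig} with $e_j=C\eta\eps$. Let $u'$ be the copy that it gives, with parameters $(a,b,\rho)$, and put $v=u-u'$. Consider the $I$ rings $\{s<|z|-1/2<2s\}$, with $s=2^{-3},\dots,2^{-I-2}$. On one of them, $\int(|v|^2+|Dv|^2)\leq C\eta\eps/I$. We fix the corresponding $s$; notice that $s\geq\kappa$.

For a radius $r$ in this ring, put $S=\partial(T|B_r)$. Each of the following conditions fails for at most $1\%$ of the radii.
\begin{itemize}
\item[(i)] $e_*:=\int_{\partial B_r}(|v|^2+|Dv|^2)\leq C\eta\eps/(Is)$.
\item[(ii)] $\int_{E_S\sm z^{-1}(\GG)}|d(z,x)|\leq C\eps/s$.
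\item[(iii)] $E_S\cap\Ef$ has length at most $200\eta/s$.
\item[(iv)] $\gamma_J(r)=(-1,0)$.
\item[(v)] Outside a set of angles of measure $\sigma$, we have $z\in\GG$ and $|w(z)-W(z)-c(r)|\leq\sigma$.
\end{itemize}
For (v) we used \eqref{eq:ang}. Over our ring, $Y$ is a cylinder with section $\Sc$. So by \eqref{eq:small} the mean length of $E_S\sm\Er$ is at most $2\pi+2\eta/s<6.3$. Hence we can choose a generic $r$ that satisfies (i)--(v) and
\begin{itemize}
\item[(vi)] $E_S\sm\Er$ has length at most $7.5$.
\end{itemize}
We call this radius $r_*$, and put $c=c(r_*)$; then $|c|\leq\beta$. Over an arc of angle $\phi$, the set $E_S\cap\Er$ has length at most $C\phi$. So $\Size(S)\leq C$.

\medskip\noindent\emph{Step 4. A competitor.}
We shall fill $S$ and deduce that
\begin{equation}\label{eq:decay}
\F_\eps(T|B_{r_*})\leq\F_\eps(\Sigma|B_{r_*})+\eta'\eps .
\end{equation}

Let $v_*(\theta)=v(r_*e^{i\theta})$. Let $\phi(r)$ be a cutoff function, equal to $0$ for $r\leq3/10$ and to $1$ for $r\geq3/8$. On $B_{r_*}$ put
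\[
\hat u=u'+V,\qquad V(re^{i\theta})=\phi(r)\int_0^1v_*(\theta+t(r_*-r))\,dt .
\]
Then $\hat u$ is $C$-Lipschitz and $\hat u=u$ on $\partial B_{r_*}$. On each circle $\partial B_r$ we have $\int|DV|^2\leq Ce_*$ and $\sup|DV|^2\leq Ce_*/(r_*-r)$.

By Lemmas~\ref{le:f} and~\ref{le:F0}, $F_0/J_z-N\leq C|DV|^2$ on planes of slope $D\hat u$. For $3/10\leq r\leq1/2-s$, the gradient $D\hat u$ tends to $Du_0$ uniformly. So $f_1(D\hat u)=0$ there, and the bound improves to $C\kappa|DV|^2$. Thus every graph over $B_{r_*}$ with $x=\hat u(z)$ has
\[
\F_0\leq N|B_{r_*}|+C(s+\kappa)e_*\leq N|B_{r_*}|+C\eta\eps/I .
\]

Take any model filling with radius $r_*$ and $r_0\to0$. Let $\hat T$ be its image under $(z,w)\mapsto(z,\hat u(z),w+c)$. The part over the axis has $\F_0=0$. Also, $D\hat u\to Du_0$ boundedly and in measure on $B_{r_*}$, and the same is true of the radial derivatives on the axis. So the integral of $|dy\wedge d(w-\bar w)|$ over $\hat T$ tends to $0$, and
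\begin{equation}\label{eq:hat}
\F_\eps(\hat T)\leq\F_\eps(\Sigma|B_{r_*})+\eps\,(C\eta/I+o(1)).
\end{equation}

It remains to connect $S$ to the boundary of such a current. Let $\mathcal C$ be the graph of $u$ over $\partial B_{r_*}$. We use coordinates $(\theta,w)$ on $\mathcal C\times\CC^2$. Let $\hat S$ be the cycle made of the graph of $W+c$ and of a half of $\Sc+c$ at $\theta=0$; see (iv). For every integer $k$, the sum of $\hat S$ and of $k$ times the circle $\Sc+c$ at $\theta=0$ bounds a current $\hat T$ as above.

Apply (ii) and Lemma~\ref{le:curve}(1) to the function $|x-u(z)|$. This splits $S$ into a cycle $S'$, on which $|x-u(z)|=O(\eps)$, and a cycle $S''$ which lies over the complement of $\GG$. We move $S'$ along segments in the $x$-direction to a cycle $S_1$ in $\mathcal C\times\CC^2$. By Lemma~\ref{le:curve}(2), $S''$ is a sum of cycles, each lying over a cube of side $O(\eps)$ in $(z,x)$-space. We move each of them into the fiber $\{(z,x)={\rm const}\}$ over the center of its cube. By (ii), these homotopies have $\F_0=O(\eps^2)$ and size $O(\eps)$. So they have $\F_\eps=O(\eps^2)$.

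By (v), we can cut the circle into at most $C/\sigma$ arcs of angle at most $8\sigma$, at generic angles where (v) holds. At each cut, $S_1$ has a single point, with multiplicity one, and it is within $\sigma$ of the point of $\hat S$. Joining the two points by a segment, we write $S_1-\hat S$ as a sum of cycles, one over each arc. We move each of them along $\mathcal C$, keeping $w$ fixed, into a single fiber. For the arc that contains $\theta=0$ we use the fiber $\theta=0$, and we call the result the \emph{main cycle}. These homotopies have $\F_0=0$. By (i), the variation of $y$ along each arc of $\mathcal C$ is at most $C\Lambda\sigma+o(1)$. The cycles have total length at most $C$. So the homotopies have $\F_1\leq C\Lambda\sigma+o(1)$.

We are left with finitely many cycles, each in a fiber, where $F_\eps$ is $\eps$ times the area. We apply Lemma~\ref{le:curve}(3) to each of them, with the circle $\Sc+c$ and with $2\delta$ in place of $\delta$. The set $E'$ consists of what comes from $\En$ and from the half circle. The set $E''$ consists of what comes from $\Ef$ and, for the cycles that come from arcs, of a further set of length at most $C\sigma$. By (iii) and (vi), the fillings have total size at most $C(\delta+(\eta/\kappa)^2+\sigma)$.

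We claim that $k=0$ for every cycle except perhaps the main one. By (iv) and (v), the two ends of $S'$ over the arc containing $\theta=0$ have $w$-coordinates at distance at least $2-2\sigma$. So this part of $S'$ uses a length at least $2-C\sigma$ of $E_S\sm\Er$. Another cycle with $k\neq0$ would use a disjoint part of $E_S\sm\Er$, of length at least $6-C\sigma$. This contradicts (vi), and the claim follows.

Adding the homotopies, the fillings, and the appropriate $\hat T$, we get an integral current $R$ with $\partial R=S$. Its size stays bounded as $\eps\to0$. By almost minimality and \eqref{eq:hat},
\[
\F_\eps(T|B_{r_*})\leq\F_\eps(\Sigma|B_{r_*})+C\eps\Big(\frac\eta I+\frac{\eta^2}{\kappa^2}+\delta+\Lambda\sigma+o(1)\Big).
\]
The constant is universal. Choosing $I,\eta,\delta,\sigma$ in this order, we get \eqref{eq:decay}.

\medskip\noindent\emph{Step 5. The next scale.}
Put
\[
h(z,x,w)=\frac8\rho\,(z-a,\ x-b,\ w-\bar c).
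\]
The preimage of $\{|z|<2\}$ is the cylinder over the disk $U'$ with center $a$ and radius $\rho/4$. We have $U'\subset B_{r_1}$, with $r_1\to1/4$. Apply \eqref{eq:reg} and \eqref{eq:near} to the ring $\{r_1<|z|<r_*\}$, and recall that $\mu\geq0$. Then \eqref{eq:decay} gives
\[
\eps^{-1}\mu(U')+\F_1(E|U')\leq\A(\Sigma|B_{1/4})+3\eta'+o(1).
\]
Since $64\cdot3\eta'<\eta$, the current $h_\#T$ satisfies Definition~\ref{def:good}(1).

The map $h$ sends $\{x=u'(z)\}$ to $\{x=u_0(z)\}$. We have $\int|u-u'|^2=O(\eps)$ on $\{1/16<|z|<3/2\}$, and $|B_2\sm\GG|=O(\eps)$. This gives (2). By \eqref{eq:ang}, $|w(z)-W(z)-\bar c|\leq\beta/50$ on the same ring, outside a set of measure $C\sigma$. This gives (3). So $h_\#T$ is good.

\medskip\noindent\emph{Step 6. The level grows.}
Interpolate, with a cutoff function of $|z|$, between the identity of $(z,w)$-space for $|z|\geq3/4$ and the $(z,w)$-part of $h/8$ for $|z|\leq1/2$. Call the result $(z^*,w^*)$, and put $r^*=|z^*|$. On bounded sets, this map moves points by at most $2\beta$ and is $2$-Lipschitz. Put
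\[
\Psi(r,w)=(r-\tfrac38)_+\,w_1^{1024}+(\tfrac38-r)_+\,w_1+\big(\tfrac18-|r-\tfrac38|\big)_+\,w_2 .
\]
On $Y\cap\{1/8\leq r\leq2\}$, the three terms are not all zero, and the nonzero ones have the same argument. So there is a universal $t_0>0$ such that $|\Psi|\geq1/C$ when $1/8\leq r\leq2$ and $\dist((r,w),Y)\leq2t_0$. We may suppose that $\delta+2\beta<t_0<1/100$.

For $t_0<t<2t_0$, let $T'=T\res\{1/8<r^*<2,\ \dist((r^*,w^*),Y)<t\}$. The slice at distance $t$ misses $\En$. By \eqref{eq:small}, we can choose $t$ so that its part in $\Ef$ has length at most $C\eta$, and its part in $\Er$, where the multiplicity is one, has length at most $C_J$. Let $d_1$ be the multiplicity of $(r^*,\arg w^*_1)_\#(T'\res\{r^*>1\})$ for radii in $(1,2)$. Let $d_2$ be that of $(r^*,\arg\Psi(r^*,w^*))_\#T'$ for radii in $(1/8,2)$.

Write $d\approx d'$ if $|d-d'|\leq C_J$ outside a set of measure $C\eta$. The derivative of $d_i$ is the sum of a measure of mass at most $C_J$ and of a measure carried by a set of length at most $C\eta$. So all the horizontal and vertical lines, except for a set of measure $C\eta$, miss that set and carry a variation of $d_i$ at most $C_J/\eta$. It follows that $d_1\approx k_1$ and $d_2\approx k_2$ for some constants $k_1,k_2$. For $1<r<2$,
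\[
d_2(r,t)=\sum_{1024t'\equiv t\ ({\rm mod}\ 2\pi)}d_1(r,t').
\]
Since $\eta$ is small, we get $|k_2-1024k_1|\leq C_J$.

The functions $d_T$ and $d_1$ come from the same map, applied to two parts of $T$ that differ only within $\Er\cup\Ef$. The contribution of $\Er$ has $L^1$ norm at most $C_J$. That of $\Ef$ is zero outside a set of measure $C\eta$. So $d_T\approx d_1$. In the same way $d_{h_\#T}(8r,t)\approx d_2(r,t)$ for $1/8<r<1/4$. Therefore $|\lev(T)-k_1|\leq C_J$ and $|\lev(h_\#T)-k_2|\leq C_J$. This proves the proposition, with a constant $C_*$ that depends only on $I,\eta,\delta,J$.
\end{proof}

It remains to choose the boundary and to iterate.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the parameters as in Proposition~\ref{prop:step}, and then a small $\eps$. By Lemma~\ref{le:ell}, there is a real analytic elliptic integrand $F^*$ with $F_\eps<F^*<F_\eps+\eps^2$ on $G(n,2)$. We choose $c_*$ so small that every $F$ in the statement satisfies
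\begin{equation}\label{eq:band}
F_\eps\leq F\leq F_\eps+\eps^2 .
\end{equation}

Over the ring $\{1<|z|<2\}$, give $\Sigma^1$ multiplicity one. Give the cylinder $\Sigma^2$ integer multiplicities that jump across $\gamma_0$ and $\gamma_J$, in such a way that the resulting current $K$ has no boundary over the open ring. Adding a multiple of the cylinder, we make sure that $d_K\geq C_*$ on three quarters of its domain.

Let $-\Gamma_0$ be the part of $\partial K$ over $\partial B_1$. Since $\gamma_J(1)=\gamma_0(1)$, the cycle $\Gamma_0$ consists of a closed graph over $\partial B_1$ and of a multiple of a circle that meets it. So $\Gamma_0$ is given by one piecewise smooth loop. Let $\mathcal B$ be the set of smooth embedded loops that are sufficiently close to this one in the uniform norm, and whose length is less than its length plus $1$. This set is nonempty and $C^1$-open. For $\Gamma\in\mathcal B$, the linear homotopy gives a current $R_\Gamma$, supported in $\{|z|>3/4\}$, with $\partial R_\Gamma=\Gamma_0-\Gamma$ and $\M(R_\Gamma)\leq\eps^2$.

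Below, $C'$ denotes constants independent of $\eps$. The cycle $\Gamma_0$ bounds model fillings, lifted by $u_0$. So by \eqref{eq:band},
\[
m(\Gamma,F)\leq\F_\eps(\Sigma|B_1)+C'\eps^2 .
\]

Let $k\geq0$ be an integer, and let $T$ be an integral current with $\partial T=\Gamma$ and
\begin{equation}\label{eq:almost}
\F(T)\leq m(\Gamma,F)+256^{-k}\eps^2 .
\end{equation}
Put $T'=T+R_\Gamma$ and $T_0=T'+K$. Then $T_0$ covers $B_2$, the current $z_\#T'$ is the unit disk, and
\begin{equation}\label{eq:start}
\F_\eps(T')\leq N|B_1|+\eps\A(\Sigma|B_1)+C'\eps^2 .
\end{equation}
Since $\F_0(T'|B_1)\geq N|B_1|$, the set $z(E_{T'})\sm B_1$ has measure at most $C'\eps$. Over the rest of the ring, $T_0$ agrees with $K$. So $T_0$ is good, if $\eps$ was chosen small enough.

For a disk $U\subset B_{3/4}$ we have $T_0|U=T|U$. If $\partial R=\partial(T|U)$, then $T-T|U+R$ has boundary $\Gamma$. So \eqref{eq:almost} and \eqref{eq:band} give
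\begin{equation}\label{eq:am}
\F_\eps(T_0|U)\leq\F_\eps(R)+\eps^2\Size(R)+256^{-k}\eps^2 .
\end{equation}
In particular $T_0$ is almost minimal. By \eqref{eq:low} and \eqref{eq:start}, the part of $T'$ over $\{|z|>1\}$ has $\A\leq2\eta$. Hence $d_{T_0}=d_K$ outside a set of measure $4\eta$, and $\lev(T_0)\geq C_*$.

We now apply Proposition~\ref{prop:step} repeatedly, and get good currents $T_1,\dots,T_k$. This is allowed because $T_i$ is the image of $T_0$ under a homothety with ratio at most $16^i$, so it is almost minimal for $i\leq k$, by \eqref{eq:am}. At each step the level is multiplied by at least $512$. Thus
\[
512^k\leq\lev(T_k)\leq\M(T_k)\leq256^k\,\M(T_0).
\]
We have proved that \eqref{eq:almost} implies $2^k\leq\M(T)+\M(K)+1$.

Given any integral current $T$ with $\partial T=\Gamma$, take the smallest $k$ for which $2^k>\M(T)+\M(K)+1$. Then \eqref{eq:almost} fails, and so
\[
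\F(T)-m(\Gamma,F)>256^{-k}\eps^2\geq\eps^2\big(2\M(T)+2\M(K)+2\big)^{-8}.
\]
This is \eqref{eq:main}.
\end{proof}

\end{document}
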